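\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cW}{\mathcal W}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\dlog}{\operatorname{dlog}}

\begin{document}
\title{Separable rational connectedness of good reductions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
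We prove that for every $n$ there is an integer $p_0(n)$ such that every smooth projective reduction, in characteristic $p>p_0(n)$, of a rationally connected $n$-fold of characteristic $0$ is separably rationally connected. In mixed characteristic, this answers a question of Starr, Tian and Zong outside a finite set of primes in each dimension, and some primes must be excluded. We also characterize separable rational connectedness by $R$-equivalence over separably closed fields. In particular, $\A^1$-connected smooth projective varieties and their smooth projective specializations are separably rationally connected in every characteristic.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety over an algebraically closed field. One says that $X$ is \emph{separably rationally connected} if there is a morphism $f:\PP^1\to X$ with $f^*T_X$ ample. In characteristic $0$ this is the same as rational connectedness, and it is both an open and a closed condition in smooth projective families \cite[IV.3]{Ko96}. In characteristic $p$ it is the hypothesis needed for the main arithmetic results on rationally connected varieties, such as those of de Jong--Starr \cite{dJS} and Koll\'ar--Szab\'o \cite{KSz}.

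Openness holds in all characteristics. Closedness is harder, because the limit of a very free curve may be obstructed. Koll\'ar \cite{Ko95} constructed degenerations of Fano hypersurfaces that are not separably rationally connected, but these degenerations are singular. Starr, Tian and Zong \cite[Question 3.9]{STZ} asked the following. If a smooth proper scheme over a discrete valuation ring has a separably rationally connected generic fibre, is its closed fibre separably rationally connected?

The known positive results mostly concern Picard rank one. Building on \cite{STZ}, Starr and Tian \cite[Corollary 7]{ST} proved that the answer is yes if the geometric generic fibre has Picard group $\Z$ and $p$ divides neither its torsion order nor its uniruling index. For complete intersections of index at least $2$, it suffices that $p$ exceed the degrees of the equations \cite[Corollary 9]{ST}. They also indicate an extension to certain complete intersections in homogeneous spaces. In all these results the excluded primes depend on the variety. Our main theorem treats all rationally connected varieties, with a bound depending only on the dimension.

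\begin{theorem}\label{main}
For every $n$ there is an integer $p_0(n)$ with the following property. Let $R$ be a discrete valuation ring of characteristic $0$ and residue characteristic $p>p_0(n)$. Let $\cX$ be a smooth projective $R$-scheme of relative dimension $n$ whose geometric generic fibre is rationally connected. Then the geometric special fibre of $\cX$ is separably rationally connected.
\end{theorem}

Rationally connected $n$-folds do not form a bounded family, so this does not follow by spreading out. Our $p_0(n)$ is not explicit. Example \ref{example} shows that, for $n\geq4$, it must be at least the largest prime not exceeding $n+1$.

The proof depends on a criterion that allows very free curves to be replaced by chains of arbitrary rational curves, provided these are defined over a separable extension of the function field. Recall that \emph{$R$-equivalence} on $X(\ell)$, for $X$ proper, is generated by $g(0)\sim g(1)$ for morphisms $g:\PP^1_\ell\to X$.

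\begin{theorem}\label{criterion}
Let $X$ be a smooth projective variety over an algebraically closed field $k$. The following are equivalent.
\begin{enumerate}
\item $X$ is separably rationally connected.
\item $X(\ell)/R$ is a single point for every separably closed field $\ell\supset k$.
\item Over some separable extension of $k(X)$, the generic point of $X$ is $R$-equivalent to a $k$-point.
\end{enumerate}
In particular, an $\A^1$-connected smooth projective variety over any field is separably rationally connected.
\end{theorem}

The new implication is (3)$\Rightarrow$(1) in positive characteristic. It also gives a specialization theorem that has no lower bound on $p$ and holds in equal characteristic as well.

\begin{theorem}\label{allp}
Let $\cX$ be a smooth projective scheme over a discrete valuation ring of residue characteristic $p>0$. Suppose that its geometric generic fibre is $\A^1$-connected, or has a unirational parametrization of degree prime to $p$. Then its geometric special fibre is separably rationally connected.
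\end{theorem}

Retract rational smooth projective varieties are $\A^1$-connected \cite{AM,KS}. Thus every good reduction of a rational, stably rational or retract rational variety is separably rationally connected.

To prove Theorem \ref{main}, we attach an invariant to the points of the generic fibre over valued fields, and push it down a tower of Mori fibre spaces. A rational curve in the base is lifted only locally, one valuation at a time, and the lifts are compared by rational curves in the fibres. The ghost homotopies of Balwe--Hogadi--Sawant \cite{BHS} are based on the same kind of local gluing. Induction along Mori fibre spaces was used for related purposes in \cite{HX,BF,Pie}, and ultraproducts were applied to rationally connected varieties in \cite{DK,Kar}. The use of the ample part of the tangent bundle along free curves goes back to Shen \cite{Shen}.

\section{Preliminaries}

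\subsection{Preliminaries on rational curves}

Throughout, $k$ is an algebraically closed field and varieties are geometrically integral. We abbreviate ``separably rationally connected'' to SRC. Over a non-closed field, the term refers to the base change to the algebraic closure.

A morphism $f:\PP^1\to V$ to a smooth variety is \emph{free} if $H^0(f^*\Omega_V(-1))=0$, and \emph{very free} if $H^0(f^*\Omega_V)=0$. Constant morphisms count as free. We use the following facts.

\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} Every finite subset of a smooth projective SRC variety $V$ lies on a very free curve \cite[IV.3.9]{Ko96}. Precomposing with a self-map of $\PP^1$ of large degree, we can therefore prescribe the values of $f:\PP^1\to V$ at $d$ distinct points and require $H^1(f^*T_V(-d))=0$.
\item\label{R2} Being SRC is an open condition in smooth projective families \cite[IV.3.11]{Ko96}.
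\item\label{R3} A smooth projective SRC variety over $k(t)$ has a rational point \cite{GHS,dJS}. If $k$ has characteristic $0$, the same holds over $k((t))$ \cite[Th\'eor\`eme 7.5]{CT}.
\end{enumerate}

The next lemma is Koll\'ar's smoothing theorem for combs \cite[II.7.9]{Ko96}. We recall the proof, since the number of teeth retained matters.

\begin{lemma}\label{comb}
Let $V$ be a smooth quasi-projective $k$-variety, $g:\PP^1\to V$ a morphism and $D\subset\PP^1$ a finite subscheme. Put $b=h^1(g^*T_V(-D))$. Let $G:C\to V$ be a comb with handle $g$ and $m$ free teeth attached outside $D$. Then there is a subcomb with at least $m-b$ teeth that deforms, in a flat projective family over an integral base and with $g|_D$ fixed, to a morphism $\PP^1\to V$.
\end{lemma}

\begin{proof}
Let $t_1,\dots,t_m$ be the points of attachment. Blow up $\PP^1\times\A^m$ along the disjoint subvarieties $\{t_i\}\times\{u_i=0\}$. This gives a family over $\A^m$ with fibre $C$ at the origin. Let $H$ be an irreducible component through $[G]$ of the $\A^m$-scheme of morphisms from this family to $V$ that agree with $g$ on $D$.

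Since the teeth are free, $h^1(G^*T_V(-D))=b$. Put $a=h^0(G^*T_V(-D))$. By \cite[II.1.7]{Ko96}, we have $\dim H\geq a-b+m$, while the fibre of $H$ over the origin has dimension at most $a$ at $[G]$. Hence at most $b$ of the $u_i$ vanish identically on $H$. Pull the family back to $H_{\rm red}$ and delete the corresponding teeth.
\end{proof}

\begin{lemma}\label{sections}
Let $\cW\to\PP^1_k$ be smooth and quasi-projective, with projective SRC fibres over a dense open subset. Let $\sigma$ be a section, $\Sigma\subset\PP^1(k)$ a finite set and $N,N'\geq0$. There is a section $\sigma'$ that agrees with $\sigma$ on $N\Sigma$ and satisfies $H^1(\sigma'^*T_{\cW/\PP^1}(-N'\Sigma))=0$.
\end{lemma}

\begin{proof}
Let $D$ contain $N\Sigma$ and three distinct points. Attach very free curves in many general fibres to $\sigma$, and apply Lemma \ref{comb}. The smoothed map $\sigma'$ has degree one over $\PP^1$ and fixes $D$, so it is a section. A section of $\Omega_{\cW/\PP^1}(N'\Sigma)$ on the subcomb vanishes on every tooth. It therefore has many zeros on the handle and is zero. By semicontinuity, $H^0(\sigma'^*\Omega_{\cW/\PP^1}(N'\Sigma))=0$, so the dual bundle is ample.
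\end{proof}

\subsection{Preliminaries on valued fields}

All valuations are nontrivial, and may have arbitrary rank.

\begin{definition}
A valued field of residue characteristic $p>0$ is \emph{tamely closed} if it is henselian, its residue field is separably closed, and its value group is divisible by every prime other than $p$.
\end{definition}

We need four standard facts; see \cite{EP} for the first three.

\begin{enumerate}[label=(V\arabic*)]
\item\label{V1} Every finite extension of a tamely closed field has degree a power of $p$.
\item\label{V2} The absolute ramification field $M^t$ of a valued field $M$ is tamely closed. Its residue field is the separable closure of that of $M$. It embeds over $M$ in every tamely closed extension of $M$.
\item\label{V3} Every valued field has an algebraic extension that is henselian, has divisible value group and has the same residue field. Indeed, take one that is maximal among algebraic extensions with the same residue field.
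\item\label{V4} Over a henselian field, smooth morphisms are open on rational points \cite[Proposition 3.1.4]{GGMB}. The rational points of a smooth variety are Zariski dense if there are any.
\end{enumerate}

A field is \emph{geometrically $C_1$} if every smooth projective SRC variety over it has a rational point. The following theorem of Kartas rests on \cite{HX}.

\begin{theorem}[{\cite[Theorem 1.1.1]{Kar}}]\label{kartas}
A henselian valued field with divisible value group, whose residue field is geometrically $C_1$ of characteristic $0$, is geometrically $C_1$.
\end{theorem}

\section{Positive points and $R$-equivalence}\label{sec:positive}

In this section $X$ is a smooth projective variety of dimension $n$ over $k$.

\begin{definition}
Let $x$ be a point of $X$ over an algebraically closed extension of $k$, and let $S\subset T_xX$ be a subspace. A \emph{witness} for $(x,S)$ is a morphism $f:\PP^1\to X$ with $f(0)=x$ such that the map
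\[
H^0(\PP^1,f^*\Omega_X)\longrightarrow S^\vee,\qquad \alpha\longmapsto\alpha(0)|_S,
\]
is injective. The pair $(x,S)$ is \emph{positive} if it has a witness.
\end{definition}

Every witness is free. The constant map is a witness for $(x,T_xX)$, and the witnesses for $(x,0)$ are the very free curves through $x$.

\begin{lemma}\label{open}
For each $r$, the tuples $(x,\xi_1,\dots,\xi_r)$ for which $(x,\langle\xi_1,\dots,\xi_r\rangle)$ is positive are the geometric points of an open $k$-subscheme of the total space of $T_X^{\oplus r}$.
\end{lemma}

\begin{proof}
Let $H$ be the scheme of free morphisms. Evaluation at $0$ is a smooth morphism $H\to X$ \cite[II.3.5.4]{Ko96}. The splitting of $f^*T_X$ shows that a free $f$ is a witness exactly when the $\xi_j$ and the image of $H^0(f^*T_X(-\infty))$ span $T_xX$. The spaces $H^0(f^*T_X(-\infty))$ form a vector bundle on $H$, so this is an open condition on $H\times_XT_X^{\oplus r}$. The projection from this scheme to $T_X^{\oplus r}$ is smooth, hence open.
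\end{proof}

Positivity is also a closed condition along rational curves, even obstructed ones.

\begin{proposition}\label{propagate}
Let $g:\PP^1\to X$ be a morphism over an algebraically closed extension of $k$, and let $V\subset H^0(g^*T_X)$ be a subspace. If $(g(t),V(t))$ is positive for one point $t$, then it is positive for every $t$.
\end{proposition}

\begin{proof}
By Lemma \ref{open}, the pair is positive for all but finitely many $t$. After a change of coordinate, it suffices to treat $t=0$. Choose $e$ such that $H^0(g^*\Omega_X(-e))=0$, and put $b=h^1(g^*T_X(-1))$. At $b+e$ general points $t_i$, attach to $g$ a witness for $(g(t_i),V(t_i))$. By Lemma \ref{comb}, a subcomb $G:C\to X$ with at least $e$ teeth deforms to some $f:\PP^1\to X$ with $f(0)=g(0)$.

Let $\alpha\in H^0(C,G^*\Omega_X)$ be such that $\alpha(0)$ annihilates $V(0)$. For $\xi\in V$, the pairing $\langle\alpha,\xi\rangle$ is a regular function on the handle, so it is identically zero. Thus $\alpha(t_i)$ annihilates $V(t_i)$. As the teeth are witnesses, $\alpha$ vanishes on each of them. Its restriction to the handle then has $e$ zeros, so $\alpha=0$.

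On the total space of the deformation, consider the sheaf of sections of the pullback of $\Omega_X$ whose value along the section $0$ annihilates $V(0)$. It is the kernel of a surjection between sheaves flat over the base. Hence it is flat and commutes with base change. We have shown that it has no nonzero sections on $C$. By semicontinuity, a general $f$ is a witness for $(g(0),V(0))$.
\end{proof}

\begin{definition}
Let $\ell\supset k$ be a field and $x\in X(\ell)$. Let $S(x)\subset x^*T_X$ be the annihilator of the kernel of $x^*\Omega_X\to\Omega_{\ell/k}$. Equivalently, $S(x)$ consists of the tangent vectors $\partial x$ obtained from $k$-derivations $\partial$ of $\ell$. We call $x$ \emph{positive over $\ell$} if $(x,S(x)\otimes_\ell\bar\ell)$ is positive.
\end{definition}

\begin{lemma}\label{basic}
Let $\ell\supset k$ be a field.
\begin{enumerate}
\item The generic point of $X$ is positive over $k(X)$. If some $k$-point is positive over $k$, then $X$ is SRC.
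\item If $\ell'/\ell$ is separable, a point $x\in X(\ell)$ is positive over $\ell$ if and only if it is positive over $\ell'$.
\item If $g:\PP^1_\ell\to X$ is a morphism and $a\in\PP^1(\ell)$, then $g(a)$ is positive over $\ell$ if and only if $g(t)$ is positive over $\ell(t)$.
\item For fixed $p=\operatorname{char}k>0$, the positive points of $X(\ell)$ are defined by a first-order formula with parameters in $k$, independent of $\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the two cases of (1), the space $S(x)$ is the whole tangent space and zero, respectively. Part (2) follows from Lemma \ref{open} and the injectivity of $\Omega_{\ell/k}\otimes\ell'\to\Omega_{\ell'/k}$.

For (3), we may assume $a=0$. A $k$-derivation $\partial$ of $\ell$ extends to $\PP^1_\ell=\PP^1_k\times_k\Spec\ell$, acting trivially on the first factor. It gives a global section $\partial g$ of $g^*T_X$. Let $V$ be spanned by these sections and by $dg(t\partial_t)$. The last section vanishes at $0$, so $V(0)=S(g(0))$. At the generic point $V$ spans $S(g(t))$, because
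\[
\Omega_{\ell(t)/k}=\bigl(\Omega_{\ell/k}\otimes\ell(t)\bigr)\oplus\ell(t)\,dt.
\]
Now apply Proposition \ref{propagate} over an algebraic closure of $\ell(t)$.

For (4), cover $X$ by finitely many open sets with \'etale coordinates. Let $b_1,\dots,b_n\in\ell$ be the coordinates of $x$. The relation $\sum a_i\,db_i=0$ is first-order in the $a_i$ and $b_i$. Indeed, choose a maximal $p$-independent subset of the $b_i$. Write the others as polynomials in these, with coefficients in $\ell^p$ and degree less than $p$ in each variable, and differentiate. Hence $S(x)$ is definable. The point $x$ is positive exactly when there are $\xi_1,\dots,\xi_n\in S(x)$ such that $(x,\xi_1,\dots,\xi_n)$ lies in the open set of Lemma \ref{open}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
Assume (1), and let $x,y\in X(\ell)$. By \ref{R1}, the $\ell$-scheme of morphisms $f$ with $f(0)=x$ and $f(1)=y$ has nonempty smooth locus. It has an $\ell$-point because $\ell$ is separably closed. This proves (2), and (2) implies (3).

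By Lemma \ref{basic}(3), positivity is constant on $R$-equivalence classes. If (3) holds, Lemma \ref{basic}(1) and (2) therefore give a positive $k$-point, and (1) follows.

Finally, let $X$ be smooth, projective and $\A^1$-connected over a field $F$. By \cite[Theorem 2.4.3]{AM}, $X$ has an $F$-point, and its generic point is $R$-equivalent to this point over $F(X)$. Thus (3) holds for $X_{\bar F}$.
\end{proof}

\section{Rational points in large characteristic}\label{sec:points}

This section provides the points needed to lift curves along Fano fibrations. Positivity is defined by derivations, so we cannot pass to perfect closures. We must therefore work over $\ell(t)$ with $\ell$ only separably closed, where \ref{R3} fails in general. We first prove a local-global principle over such fields, and then apply it to bounded families.

\subsection{Sections through the smooth locus}

Proposition \ref{smoothlocus} below is a case of weak approximation. A proof of weak approximation for all SRC varieties by Starr and Tian is announced in \cite{CaT}. We prove the case that we need, and claim no priority for it. The argument combines the degeneration of covers in \cite{GHS,dJS} with formal patching, in the spirit of Roth--Starr \cite{RS}.

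\begin{notation}
For $s\in\PP^1(k)$, let $t_s$ be a local parameter. Put $O_s=k[[\eps,t_s]]$ and $A_s=O_s[1/t_s]$. The ring $A_s$ is a principal ideal domain contained in $k((\eps))((t_s))$. Closeness refers to the $t_s$-adic topology.
\end{notation}

\begin{lemma}\label{patch}
Let $\Sigma\subset\PP^1(k)$ be finite and nonempty, and let $U=\PP^1\setminus\Sigma$. Let $W\to U\times_k\Spec k[[\eps]]$ be smooth and quasi-projective. Assume that its reduction $W_0\to U$ modulo $\eps$ is projective with SRC fibres. Suppose that points $y_s\in W(A_s)$, for $s\in\Sigma$, all reduce modulo $\eps$ to one section $\sigma\in W_0(U)$. Then $W$ has a $k((\eps))(t)$-point that is arbitrarily close to $y_s$ in $W(k((\eps))((t_s)))$ for every $s\in\Sigma$.
\end{lemma}

\begin{proof}
Fix an embedding of $W$ in a projective space $\PP^m$ over the base.

\smallskip\noindent\textbf{Step 1: Local charts.}
The section $y_s$ lies in an affine open subscheme $V$ of $W_{A_s}$. To obtain one, choose a form of large degree that is invertible along $y_s$ and vanishes on the boundary of $W_{A_s}$ in its closure. Finite projective $A_s$-modules are free. We can therefore embed $V$ in an affine space with coordinates $(z,w)$, where $z=(z_1,\dots,z_n)$, so that $y_s$ is the origin and its tangent space is $w=0$.

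The ideal of $V$ contains elements $w_j-P_j(z,w)$ with $P_j\in(z,w)^2$. These define a scheme that is smooth along the origin, of the same relative dimension as $V$. It thus coincides with $V$ on an open set $h\neq0$, where $h(0)=1$. Divide all the coordinates by a large power $t_s^N$. We may then assume that
\[
P_j\in t_sO_s[z,w],\qquad h\in1+t_sO_s[z,w].
\]
By Hensel's lemma, each $z\in O_s^n$ extends to a unique solution $(z,w)$ with entries in $O_s$. Call the resulting point $\Phi_s(z)\in W(A_s)$. The functions $z_i$ are \'etale coordinates along it. By increasing $N$, we make all the points $\Phi_s(z)$ as close to $y_s$ as required.

\smallskip\noindent\textbf{Step 2: A positive section.}
If $\sigma'\in W_0(U)$ is close enough to $\sigma$ at $\Sigma$, then $\sigma'\equiv\Phi_s(z_s)\bmod\eps$ for some $z_s\in O_s^n$. Let $\Lambda_s\subset\sigma'^*T_{W_0/U}\otimes k((t_s))$ be the lattice on which $dz_1,\dots,dz_n$ are integral. These lattices extend $\sigma'^*T_{W_0/U}$ to a vector bundle $\mathcal T$ on $\PP^1$.

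By N\'eron smoothening \cite[3.1/3]{BLR}, $W_0$ extends to a smooth quasi-projective $\cW\to\PP^1$ to which $\sigma$ extends. By continuity, there is one integer $N'$ such that $\sigma'^*T_{\cW/\PP^1}(-N'\Sigma)\subset\mathcal T$ for all $\sigma'$ close enough to $\sigma$. Lemma \ref{sections} now allows us to choose $\sigma'$ with $H^1(\mathcal T)=0$. This says that the map
\begin{equation}\label{cech}
\Gamma(U,\sigma'^*T_{W_0/U})\oplus\bigoplus_s\Lambda_s\longrightarrow\bigoplus_s\sigma'^*T_{W_0/U}\otimes k((t_s))
\end{equation}
is surjective.

\smallskip\noindent\textbf{Step 3: Patching.}
Suppose that $\sigma_j\in W(U\times\Spec k[\eps]/\eps^j)$ lifts $\sigma'$ and agrees with $\Phi_s(z_s)$ modulo $\eps^j$ for every $s$. Since $U$ is affine, $\sigma_j$ lifts modulo $\eps^{j+1}$. The differences between a lift and the $\Phi_s(z_s)$ form an element of the target of \eqref{cech}. By surjectivity, we can remove them by changing the lift and changing each $z_s$ by a multiple of $\eps^j$. In the limit we obtain a formal section $\hat\sigma$ over $U$ and vectors $z_s\in O_s^n$ that agree to all orders.

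The section $\hat\sigma$ defines a line subbundle of $\OO^{m+1}$ over $U$. The point $\Phi_s(z_s)\in\PP^m(A_s)$ is represented by a map $O_s\to O_s^{m+1}$ that is a subbundle after inverting $t_s$. Modulo each power of $\eps$, these data glue to a line bundle on the projective line with a map to $\OO^{m+1}$. By Grothendieck's existence theorem, they come from a map $\mathcal L\to\OO^{m+1}$ on $\PP^1_{k[[\eps]]}$.

This defines a point of $\PP^m$ over the local ring at the generic point of the closed fibre. It lies in $W$, because it does so modulo every power of $\eps$. Its image over the fraction field of $O_s$ is $\Phi_s(z_s)$, so it is the required point.
\end{proof}

\begin{proposition}\label{smoothlocus}
Let $\cZ\to\PP^1_k$ be projective, with smooth SRC generic fibre $Z$. Let $\cZ^\circ$ be its relative smooth locus. If $\cZ^\circ\to\PP^1$ is surjective, then it has a section.
\end{proposition}

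\begin{proof}
Put $F=k(t)$. Let $\Sigma$ be a finite nonempty set outside which $\cZ$ is smooth with SRC fibres. For each $s\in\Sigma$, the scheme $\cZ^\circ$ has a section over an \'etale neighbourhood of $s$. This gives a point of $Z$ over a finite separable extension $E_s\subset k((t_s))$ of $F$. Write
\[
F\times\prod_sE_s=F[x]/(f),
\]
with $f$ monic and separable of degree $d$. Using \ref{R3} on the first factor, we get $y\in Z(F[x]/(f))$.

Enlarge $\Sigma$ so that, outside it, $f$ has regular coefficients and invertible discriminant. For every $s\in\Sigma$ there is a root $x_s\in k((t_s))$ of $f$ with $y(x_s)\in\cZ^\circ(k[[t_s]])$. At the added points, the root in $F$ has this property. Choose the coordinate $t$ so that $\infty\notin\Sigma$, and put $U=\A^1\setminus\Sigma$.

\smallskip\noindent\textbf{Step 1: Moving the cover.}
By strong approximation, there is a monic polynomial $f_1=(x-\rho)h$, with $\rho\in k[U]$ and $h\in k[U][x]$, such that $\rho$ is very close to $x_s$ and $h$ is very close to $f/(x-x_s)$ at every $s\in\Sigma$. Then $f_1$ is separable. Put $f_\eps=f+\eps(f_1-f)$. For each $s\in\Sigma$, we have the following.
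\begin{enumerate}[label=(\alph*)]
\item The polynomial $f_\eps$ has a root $x_s(\eps)\in k[\eps]((t_s))$ with $x_s(1)=\rho$.
\item The polynomial $f$ has a root $\xi_s\in A_s[x]/(f_\eps)$ with $\xi_s\equiv x\bmod\eps$. It is sent to $x_s$ by the substitution $x\mapsto x_s(\eps)$.
\end{enumerate}
To see this, rescale $x$ so that $f$ is integral at $s$. Then $t_s^e\in(f,f')$ for some $e$, and we may assume $f_1\equiv f\bmod t_s^N$ with $N$ large compared with $e$. Newton's lemma in the complete rings $k[\eps][[t_s]]$ and $O_s[x]/(f_\eps)$ produces roots close to $x_s$ and to $x$, respectively. The two identifications follow because $f_1$ and $f$ each have only one root close to $x_s$.

Let $W$ be the Weil restriction of $\cZ$ along the finite flat cover of $U\times\Spec k[[\eps]]$ defined by $f_\eps$. It is smooth and quasi-projective. The fibres of $W_0\to U$ are $d$-th powers of fibres of $\cZ$, and $y$ defines a section of $W_0$. For $s\in\Sigma$, put $y_s=y(\xi_s)\in W(A_s)$. It reduces to $y$ modulo $\eps$.

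At $\infty$, the polynomial $f$ has roots $r_1,\dots,r_d\in k[[t_\infty]]$ with distinct reductions. By \ref{R1} and deformation theory, there is a morphism $\psi:\PP^1_{k[[t_\infty]]}\to\cZ$ over the base with $\psi(r_j)=y(r_j)$ for all $j$. Put
\[
y_\infty=\psi(x)\in\cZ(A_\infty[x]/(f_\eps))=W(A_\infty).
\]
This also reduces to $y$ modulo $\eps$. Lemma \ref{patch}, applied to $\Sigma\cup\{\infty\}$, gives a point $y'\in Z(k((\eps))(t)[x]/(f_\eps))$. By (b), we may take $y'(x_s(\eps))$ close to $y(x_s)$. In particular,
\begin{equation}\label{insmooth}
y'(x_s(\eps))\in\cZ^\circ\bigl(k((\eps))[[t_s]]\bigr)\qquad(s\in\Sigma).
\end{equation}

\smallskip\noindent\textbf{Step 2: Specializing to $\eps=1$.}
The point $y'$ is defined over $k_1(t)[x]/(f_\eps)$ for some subfield $k_1\subset k((\eps))$ finitely generated over $k(\eps)$. Complete $k_1$ at a discrete valuation that is trivial on $k$ and positive on $\eps-1$. This gives a $k$-embedding $k_1\to k'((\delta))$, with $k'$ algebraically closed, under which $\eps$ maps into $1+\delta k'[[\delta]]$. Condition \eqref{insmooth} continues to hold, with $k'((\delta))$ in place of $k((\eps))$.

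The simple root $\rho$ of $f_1$ lifts to a root $\tilde\rho\in k'(t)[[\delta]]$ of $f_\eps$. By properness, $y'(\tilde\rho)$ has a reduction $\sigma\in Z(k'(t))$. For $s\in\Sigma$, the root $x_s(\eps)$ lies in the Dedekind ring $A'_s=k'[[\delta,t_s]][1/t_s]$. Hence $y'(x_s(\eps))$ extends to a point of $\cZ(A'_s)$. By (a) and the uniqueness in Hensel's lemma, $x_s(\eps)=\tilde\rho$ in $k'((t_s))[[\delta]]$. So all these points reduce to $\sigma$ modulo $\delta$.

Apply Lemma \ref{patch} over $k'$ to the constant deformation of $\cZ|_{\PP^1\setminus\Sigma}$. We obtain a point of $Z(k'((\delta))(t))$ close to $y'(x_s(\eps))$ at each $s\in\Sigma$. By \eqref{insmooth}, it is a section of $\cZ^\circ$ over $k'((\delta))$. The scheme of sections of $\cZ^\circ$ is thus nonempty, and so has a $k$-point.
\end{proof}

\begin{corollary}\label{hasse}
Let $\ell$ be separably closed, and let $Z$ be a smooth projective SRC variety over $\ell(t)$. If $Z$ has a point over the henselization of $\ell(t)$ at every closed point of $\PP^1_\ell$, then it has an $\ell(t)$-point.
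\end{corollary}

\begin{proof}
By N\'eron smoothening, $Z$ has a projective model whose relative smooth locus $\cZ^\circ$ surjects onto $\PP^1_\ell$. By Proposition \ref{smoothlocus} and Lemma \ref{sections}, $\cZ^\circ$ has an unobstructed section over $\bar\ell$. The $\ell$-scheme of sections therefore has nonempty smooth locus, and hence an $\ell$-point.
\end{proof}

\subsection{Bounded families}

By a \emph{bounded family} we mean a smooth projective morphism $\cF\to T$ of $\mathbb Q$-schemes of finite type with rationally connected geometric fibres.

\begin{proposition}\label{bounded}
For every bounded family $\cF\to T$ there is an integer $p(\cF)$ with the following property. Let $M$ be a valued field of characteristic $0$ and residue characteristic $p>p(\cF)$, and let $\tau\in T(M)$.
\begin{enumerate}
\item If $M$ is tamely closed, then $\cF_\tau(M)\neq\emptyset$. Any two points of $\cF_\tau(M)$ are of the form $g(0)$ and $g(1)$ for some $g:\PP^1_M\to\cF_\tau$.
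\item If $M$ is henselian, with divisible value group and with residue field $\ell(t)$ for a separably closed field $\ell$, then $\cF_\tau(M)\neq\emptyset$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \ref{R1}, over the residue field of any point of $\cF\times_T\cF$, the two points of the fibre are joined by a morphism from $\PP^1$ after a finite extension. By spreading out and noetherian induction, the degree of this extension is bounded. Likewise, every fibre has a closed point of bounded degree. Part (1) now follows from \ref{V1}.

\smallskip\noindent\textbf{Claim.}
Let $A$ be a finitely generated ring, and let $\cZ\to\Spec A$ be smooth and projective with SRC fibres. For all large $p$, all separably closed fields $\ell$ of characteristic $p$ and all homomorphisms $A\to\ell(t)$, the corresponding fibre has a rational point.

\smallskip
The assertion that every fibre of $\cZ$ over a given field has a rational point is a first-order sentence $\varphi$. By Corollary \ref{hasse}, it suffices to prove $\varphi$ for henselian discretely valued fields of large characteristic with separably closed residue field. Consider an ultraproduct of such fields, with characteristics tending to infinity. By the Ax--Kochen--Ershov theorem, it is elementarily equivalent to $\kappa((u))$ for an algebraically closed field $\kappa$ of characteristic $0$. It satisfies $\varphi$ by \ref{R3}. The Claim follows from \L o\'s's theorem.

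Suppose that (2) fails for fields $M_i$ with residue characteristics tending to infinity. Let $M_\infty$ be a nonprincipal ultraproduct of the $M_i$. It is henselian, with divisible value group. Its residue field $m_\infty$ has characteristic $0$ and is an ultraproduct of fields $\ell_i(t)$. By \ref{R2}, any smooth projective SRC variety over $m_\infty$ spreads out to a family as in the Claim. So $m_\infty$ is geometrically $C_1$. By Theorem \ref{kartas}, so is $M_\infty$. But the counterexamples over the $M_i$ give a fibre of $\cF$ over $M_\infty$ without rational points, a contradiction.
\end{proof}

We call a smooth quasi-projective variety in characteristic $0$ rationally connected if a smooth compactification is.

\begin{lemma}\label{mori}
For each $n$ there is a bounded family $\cF_n\to T_n$ with the following property. Let $K$ be algebraically closed of characteristic $0$, and let $X$ be a smooth rationally connected $K$-variety with $1\leq\dim X\leq n$. There are a smooth rationally connected $K$-variety $B$ of smaller dimension and a morphism $B\to T_n$ such that some dense open subset of $X$ is isomorphic to an open subset of $B\times_{T_n}\cF_n$ that surjects onto $B$.
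\end{lemma}

\begin{proof}
By \cite{BCHM}, $X$ is birational to a Mori fibre space with terminal singularities. Its base $B$ is rationally connected. Its generic fibre $F$ is a terminal Fano variety over $K(B)$, and is geometrically rationally connected \cite{Zh}.

By Birkar's theorem \cite[Theorem 1.1]{Bir}, there is an integer $m=m(n)$ such that $-mK_F$ is very ample, with only finitely many possible Hilbert polynomials and ambient projective spaces; compare \cite{Pie}. This linear system is defined over $K(B)$. Hence $F$ is a $K(B)$-point of a finite union $H$ of Hilbert schemes over $\mathbb Q$ that depends only on $n$.

By resolution and noetherian induction, the locus in $H$ of geometrically integral fibres has a finite stratification over which the universal family admits a simultaneous resolution. Let $\cF_n\to T_n$ be the disjoint union of those resolved families whose fibres are rationally connected. Then $F$ is birational over $K(B)$ to a fibre of $\cF_n$. Shrinking $B$ gives the assertion.
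\end{proof}

\section{Specialization of separable rational connectedness}

Fix an algebraically closed valued field $K$ whose residue field $k$ has characteristic $p>0$. In this section, a valued field means a valued extension of $K$. Theorem \ref{main} will be proved in three steps.
\begin{itemize}
\item[(i)] We record, in the notion of a colouring, the properties of the function that tells whether a point has positive reduction.
\item[(ii)] We show that every colouring is constant along rational curves.
\item[(iii)] We show that, for large $p$, colourings descend along the fibrations of Lemma \ref{mori}.
\end{itemize}

\subsection{Colourings}

\begin{definition}
A \emph{colouring} of a smooth $K$-variety $Y$ is a collection of maps $c_M:Y(M)\to\{0,1\}$, one for each valued field $M$, satisfying the following conditions.
\begin{enumerate}[label=(C\arabic*)]
\item\label{C1} For every embedding $M\to M'$ with separable residue field extension, $c_{M'}$ restricts to $c_M$.
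\item\label{C2} Suppose that $M$ has residue field $\ell(t)$, with $\ell\supset k$ separably closed. Let $M_0$ be the same field, with its valuation composed with the $t$-adic valuation of $\ell(t)$. Then $c_{M_0}=c_M$.
\item\label{C3} For tamely closed $L$, the map $c_L$ is locally constant. The set $c_L^{-1}(1)$ is defined by a first-order formula of valued fields, with parameters in $K$, that is independent of $L$.
\end{enumerate}
\end{definition}

A colouring restricts to a colouring of any open subvariety.

\begin{lemma}\label{model}
Let $\cX$ be a smooth projective scheme over the valuation ring of $K$, with connected fibres $X$ and $X_0$. For $y\in X(M)$, put $c_M(y)=1$ if the reduction of $y$ is positive over the residue field of $M$, and $c_M(y)=0$ otherwise. Then:
\begin{enumerate}
\item $c$ is a colouring of $X$;
\item if $K(X)$ is given the valuation defined by $X_0$, the generic point of $X$ has colour $1$;
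\item if some $K$-point has colour $1$, then $X_0$ is SRC.
\end{enumerate}
\end{lemma}

\begin{proof}
Condition \ref{C1} follows from Lemma \ref{basic}(2). In the setting of \ref{C2}, the reduction of $y$ for $M$ is the generic point $g(t)$ of a morphism $g:\PP^1_\ell\to X_0$. Its reduction for $M_0$ is $g(0)$, so Lemma \ref{basic}(3) applies. The reduction map is locally constant and definable, so \ref{C3} follows from Lemma \ref{basic}(4).

The local ring of $\cX$ at the generic point of $X_0$ is a valuation ring with residue field $k(X_0)$. Parts (2) and (3) therefore follow from Lemma \ref{basic}(1).
\end{proof}

\begin{proposition}\label{curves}
Let $c$ be a colouring of $Y$, let $L$ be tamely closed, and let $\gamma:\PP^1_L\dashrightarrow Y_L$ be a rational map. Then $c_L(\gamma(a))$ is the same for all $a\in\PP^1(L)$ at which $\gamma$ is defined.
\end{proposition}

\begin{proof}
It suffices to compare $a=0$ and $a=\infty$, assuming that $\gamma$ is defined at both. By \ref{V3} and \ref{C1}, we may assume that the value group $\Gamma$ of $L$ is divisible. Let $v$ be the valuation and $\ell$ the residue field.

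A \emph{cut} $\xi$ is a partition $\Gamma=\Gamma^-\sqcup\Gamma^+$ with $\Gamma^-<\Gamma^+$, where one part may be empty. Its \emph{neighbourhoods} are the intervals $(r,r')$ with $r\in\Gamma^-\cup\{-\infty\}$ and $r'\in\Gamma^+\cup\{+\infty\}$. There is a unique extension of $v$ to $L(t)$ for which $v(t)$ lies between $\Gamma^-$ and $\Gamma^+$. Its residue field is $\ell$. Let $c(\xi)$ be the colour of $\gamma(t)$ for this valuation.

\smallskip\noindent\textbf{Claim.}
The cut $\xi$ has a neighbourhood $I$ such that $\gamma(a)$ is defined and has colour $c(\xi)$ whenever $v(a)\in I$.

\smallskip
Small neighbourhoods avoid the values of the finitely many nonzero points where $\gamma$ is undefined. If the Claim fails, choose for every such neighbourhood $I$ an element $a_I$ with $v(a_I)\in I$ and $c_L(\gamma(a_I))\neq c(\xi)$. Take an ultrafilter containing all the sets $\{I:I\subset I_0\}$. The $a_I$ define an element $a$ of the ultrapower $L^*$, and $v(a)$ realizes $\xi$. Thus $t\mapsto a$ is an embedding of valued fields $L(t)\to L^*$. The residue field of $L^*$ is an ultrapower of $\ell$, hence separable over $\ell$. By \ref{C1}, $\gamma(a)$ has colour $c(\xi)$. Since $L^*$ is tamely closed, this contradicts \ref{C3} and \L o\'s's theorem. The Claim is proved.

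For $r\in\Gamma$, let $r^-$ and $r^+$ be the cuts immediately below and above $r$. The Gauss valuation with $v(t)=r$ has residue field $\ell(u)$. Composing it with the $u$-adic and $u^{-1}$-adic valuations gives the valuations of $r^+$ and $r^-$. So \ref{C2} gives $c(r^-)=c(r^+)$. Denote this common value by $\phi(r)$. By the Claim, $\phi$ equals $c(\xi)$ on a neighbourhood of each cut $\xi$.

Write $-\infty$ and $+\infty$ for the two extreme cuts. Let $\Gamma^-$ be the set of $r$ such that $\phi=c(-\infty)$ on $(-\infty,r]$. It is nonempty. Suppose that its complement $\Gamma^+$ is nonempty. Then $\phi$ is constant on some interval $(r,r')$ with $r\in\Gamma^-$ and $r'\in\Gamma^+$. The constant equals both $c(r^+)=\phi(r)$ and $c(r'^-)=\phi(r')$. Hence $r'\in\Gamma^-$, a contradiction.

Thus $\phi$ is constant, and $c(-\infty)=c(+\infty)$. By the Claim and the local constancy of $c_L$, these two values are the colours of $\gamma(\infty)$ and $\gamma(0)$.
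\end{proof}

\begin{proof}[Proof of Theorem \ref{allp}]
Extend the valuation to the algebraic closure $K$ of the fraction field, and use the colouring of Lemma \ref{model}. Put $L=K(X)^t$. The generic point $\eta\in X(L)$ has colour $1$.

If $X$ is $\A^1$-connected, then $\eta$ is $R$-equivalent to a $K$-point by \cite[Theorem 2.4.3]{AM}. Suppose instead that $\pi:\PP^n\dashrightarrow X$ has degree prime to $p$. Then $K(\PP^n)\otimes_{K(X)}L$ is a product of fields. By \ref{V1}, one factor is $L$, so $\eta$ lifts to $\PP^n(L)$. Join the lift by a line to a $K$-point in the domain of $\pi$.

In both cases, Proposition \ref{curves} and \ref{C1} give a $K$-point of colour $1$. Lemma \ref{model}(3) completes the proof.
\end{proof}

\subsection{Descent along Fano fibrations}

We now assume that $K$ has characteristic $0$.

\begin{proposition}\label{descent}
Let $\cF\to T$ be a bounded family, and suppose that $p>p(\cF)$. Let $B$ be a smooth $K$-variety with a morphism to $T$. Let $Y\subset B\times_T\cF$ be an open subset such that $\pi:Y\to B$ is surjective. Then every colouring $c$ of $Y$ is of the form $c'\circ\pi$ for a colouring $c'$ of $B$.
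\end{proposition}

\begin{proof}
Let $L$ be tamely closed and $b\in B(L)$. By Proposition \ref{bounded}(1) and \ref{V4}, the fibre $Y_b$ has an $L$-point. By Propositions \ref{bounded}(1) and \ref{curves}, all its $L$-points have the same colour. Define $c'_L(b)$ to be that colour.

For $i=0,1$, we have $(c'_L)^{-1}(i)=\pi(c_L^{-1}(i))$. These sets are uniformly definable, and they are open by \ref{V4}. This proves \ref{C3}. Lifting $b$ to $Y(L)$ proves \ref{C1} for embeddings of tamely closed fields.

For an arbitrary valued field $M$, put $c'_M(b)=c'_{M^t}(b)$. By \ref{V2}, an embedding $M\to M'$ with separable residue extension extends to an embedding $M^t\to M'^t$, again with separable residue extension. So $c'$ is well defined and satisfies \ref{C1}. Moreover, $c_M=c'_M\circ\pi$ for every $M$.

Finally, let $M$ be as in \ref{C2}, and let $b\in B(M)$. By \ref{V3}, there is a henselian extension $M'$ of $M$ with divisible value group and the same residue field $\ell(t)$. By Proposition \ref{bounded}(2) and \ref{V4}, the point $b$ lifts to some $y\in Y(M')$. The fields $M_0\subset M'_0$ both have residue field $\ell$. Therefore
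\[
c'_M(b)=c'_{M'}(b)=c_{M'}(y)=c_{M'_0}(y)=c'_{M'_0}(b)=c'_{M_0}(b).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $p_0(n)=p(\cF_n)$, with $\cF_n$ as in Lemma \ref{mori}. Extend the valuation of $R$ to the algebraic closure $K$ of its fraction field.

We show, by induction on the dimension, that every colouring of a smooth rationally connected $K$-variety of dimension at most $n$ is constant on a dense open subset. Here constancy means over all valued fields at once. In dimension $0$ this follows from \ref{C1}, because every extension of $k$ is separable. In positive dimension, Lemma \ref{mori} and Proposition \ref{descent} show that, on a dense open subset, the colouring is pulled back from a rationally connected variety of smaller dimension. This completes the induction.

Apply this to the colouring of $X=\cX_K$ in Lemma \ref{model}. The generic point has colour $1$, so the constant colour is $1$. The dense open subset has a $K$-point. By Lemma \ref{model}(3), the special fibre is SRC.
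\end{proof}

\section{The size of the bound}

We finish by showing that $p_0(n)$ must grow with $n$. As in \cite{Ko95}, the obstruction is a differential form: an SRC variety has no nonzero global $2$-form, since very free curves cover it.

\begin{example}\label{example}
Let $p\geq5$ be prime, $k=\overline{\F}_p$ and $R=W(k)$. There is a smooth projective $R$-scheme of relative dimension $p-1$ whose geometric generic fibre is rationally connected and whose special fibre $X_0$ has a nonzero global $2$-form.
\end{example}

\begin{proof}
View $\F_{p^2}$ as an affine plane over $\F_p$, and put $C=\{s:s^{p+1}=1\}$. This conic has $p+1$ points, no three of which are collinear. Let
\[
\Lambda=\Bigl\{a\in\Z^C:\sum a_s=0\Bigr\},\qquad
\Lambda'=\Bigl\{a\in\Lambda:\sum a_ss=0\Bigr\},
\]
so that $\Lambda/\Lambda'=\F_{p^2}$. Let $P=\PP^p_R/\mu_p^2$ be the toric scheme in which the coordinate $x_s$ has character $s$. Its character lattice is $\Lambda'$.

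Call a monomial $x^a$ of degree $p$ \emph{admissible} if $\sum a_ss=0$. The admissible monomials include the $x_s^p$, so they form a linear system on $P$ without base points. For nonempty $I\subset C$, let $O_I$ be the orbit on which exactly the $x_s$ with $s\in I$ are nonzero. It is a torus with character lattice $\Lambda'_I=\Lambda'\cap\Z^I$. If $|I|\geq3$, then $I$ affinely spans the plane, and the toric chart of $O_I$ is $O_I\times\A^{C\setminus I}$.

\smallskip\noindent\textbf{Claim.}
If $|I|\geq3$, the $1$-jets of the admissible monomials at any point of $O_I(k)$ span a space of dimension at least $|I|$.

\smallskip
Fix three points $\Delta\subset I$, and divide by $x_{s_0}^p$ for some $s_0\in\Delta$. A monomial supported in $I$ becomes a character $m\in\Lambda'_I$. Its jet is proportional to $(1,m)\in\F_p\oplus\Lambda'_I/p\Lambda'_I$. The three monomials $x_s^p$ with $s\in\Delta$ have independent jets, because they generate the saturated sublattice $\Lambda'_\Delta$.

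For each $j\notin\Delta$, define a functional $\lambda_j$ on jets. It is the $j$-th coordinate of $m$ modulo $p$ if $j\in I$, and the $j$-th normal derivative if $j\notin I$. It vanishes on monomials that do not involve $x_j$. Call four points of $C$ a \emph{trapezoid} if they lie on two parallel lines.

Suppose that $I$ contains no trapezoid. For $j\in I\setminus\Delta$, the affine relation among the points of $\Delta\cup\{j\}$ has four nonzero coefficients, no two of which sum to zero. By the terminal lemma \cite[(5.4)]{Reid}, some nonzero multiple of it has least positive residues with sum $p$. This gives an admissible monomial supported on $\Delta\cup\{j\}$ with $\lambda_j\neq0$. Thus the rank is at least $|I|$.

Suppose that $I$ contains a trapezoid $J$, and take $\Delta\subset J$. Add $i$ elements from one parallel side and $p-1-i$ from the other. By the Cauchy--Davenport theorem, these sums fill a line. As $i$ runs from $0$ to $p-1$, the lines fill the plane. So for every $j\in C\setminus J$ there is an admissible monomial $x_jx^b$ with $b$ supported in $J$. The rank is therefore at least $3+(p-3)=p$. This suffices unless $I=C$.

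If $I=C$, choose $z\in C$ with $z^4\neq1$ and take $J=\{\pm1,\pm z\}$. Since $z+z^{-1}\in\F_p\setminus\{0,\pm2\}$, there are a sign and an odd integer $1\leq e\leq p-4$ such that $z+z^{-1}\pm e=0$. Multiply
\[
x_zx_{1/z}\,x_{\pm1}^e\,(x_1x_{-1})^{(p-4-e)/2}
\]
by $x_1x_{-1}$ and by $x_zx_{-z}$. Both products are admissible. The difference of their normalized jets is killed by $\lambda_j$ for $j\notin J$, and it is independent of the jets of the $x_s^p$. So the rank is $p+1$, which proves the Claim.

\smallskip
Since $\dim O_I=|I|-1$, the Claim shows that a general member $X'\subset P_k$ is smooth along every $O_I$ with $|I|\geq3$. It misses the orbits with $|I|=1$. If $I=\{s,s'\}$, its equation on $O_I$ is linear in the coordinate $(x_s/x_{s'})^p$, so $X'\cap O_I$ is one reduced point.

Choose a projective toric resolution $\widetilde P\to P$ that is an isomorphism over the smooth locus. Over the chart of an orbit with $|I|=2$, it is a product with $O_I$. Hence the preimage $X_0$ of $X'$ is smooth. Lift the equation to $R$ so that it is general on the generic fibre. Its zero scheme in $\widetilde P$ is smooth and projective over $R$. The generic fibre is birational to the quotient by $\mu_p^2$ of a smooth hypersurface of degree $p$ in $\PP^p$. It is therefore rationally connected, and $X_0$ is connected.

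For $a\in\Lambda$, put $\varphi_a=x^{pa}$. In characteristic $p$, the form $\dlog\varphi_a$ depends only on the class of $a$ in $\Lambda/\Lambda'$. For $a,b$ giving a basis of this quotient, put
\[
\omega=\dlog\varphi_a\wedge\dlog\varphi_b.
\]
This form is nonzero on the torus, and a change of basis multiplies it by a scalar. By the Claim for $I=C$, every hyperplane in a tangent space of the torus is tangent to some member of the linear system. So $\omega$ restricts nontrivially to a general $X_0$.

It remains to check that $\omega$ is regular along the valuation $w$ of each prime divisor of $X_0$. Consider the linear form $a\mapsto w(\varphi_a)\bmod p$ on $\Lambda/\Lambda'$. If it is zero, both factors of $\omega$ are regular. Otherwise, let $O_I$ contain the centre of $w$. The functions $(x_s/x_{s'})^p$ with $s,s'\in I$ are units at $w$, so $I$ is collinear. Hence $I=\{s,s'\}$ and the centre is a closed point. Choose the basis so that $\varphi_a=(x_s/x_{s'})^p$. This is a unit whose image $\bar\varphi_a$ in the residue field of $w$ is constant. The logarithmic form $\omega$ has residue $\pm w(\varphi_b)\dlog\bar\varphi_a=0$, so it is regular.
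\end{proof}

Taking products with projective spaces, we see that $p_0(n)\geq p$ for every prime $p$ with $5\leq p\leq n+1$. We do not know whether Theorem \ref{main} holds with $p_0(n)=n+1$.

\end{document}
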